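\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}

\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\ddb}{i\partial\bar\partial}

\title{The Albanese fibres of special manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how far the Albanese fibres of a special projective manifold can be from being special. Contrary to a theorem of Campana and Claudon, they need not be special, already for threefolds. We prove instead, for all special compact K\"ahler manifolds, that repeatedly taking the base of the core makes the very general fibre special in at most as many steps as the Albanese torus has simple factors. This bound is attained for every abelian variety, and we find all possible dimensions of the successive cores. We also describe the possible multiple fibres, and we recover the application to universal covers.
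\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compact K\"ahler manifold is \emph{special}, in the sense of Campana \cite{Ca04}, if none of its fibrations has a positive-dimensional orbifold base of general type. An arbitrary compact K\"ahler manifold $F$ has a \emph{core} $F\dashrightarrow C(F)$, a fibration with special fibres and with orbifold base of general type. Thus $F$ is special exactly when $C(F)$ is a point. The definitions and facts that we need are collected in the appendix.

Specialness passes to images and to finite \'etale covers, but not to the fibres of arbitrary fibrations. Campana asked whether it passes to the fibres of the Albanese map $\alpha_X$ \cite[Question 5.4]{Ca04}. For a special projective manifold $X$, the literature contains two statements:
\begin{enumerate}[(i)]
\item The very general fibre of $\alpha_X$ is special. This is the main theorem of Campana and Claudon \cite[Th.~1 and Th.~2.4]{CC}.
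\item The map $\alpha_X$ has no multiple fibre in codimension one. This is stated in \cite[Prop.~5.3]{Ca04}, and the corrected proof in \cite{Ca23} rests on (i).
\end{enumerate}
\emph{Both statements are false.} Examples \ref{ex1} and \ref{ex2} are elementary counterexamples, obtained by resolving a quotient of a product of three curves by $(\ZZ/2)^2$. Remark \ref{gap} locates the error.

Our purpose is to find the optimal replacement for (i). We regard $C(F)$ as a projective manifold, defined up to birational equivalence, and forget its orbifold divisor. It then has a core of its own, and we put
$$C^0(F)=F,\qquad C^{i+1}(F)=C(C^i(F)).$$
For a compact complex torus $A$, let $\lambda(A)$ be the greatest length $\ell$ of a chain of subtori $0=A_0\subsetneq\dots\subsetneq A_\ell=A$. This is an isogeny invariant. For an abelian variety it is the number of simple factors, counted with multiplicity.

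\begin{main}\label{main}\leavevmode
\begin{enumerate}[\rm(1)]
\item Let $X$ be a special compact K\"ahler manifold, $A=\Alb(X)$, and $F$ a very general fibre of $\alpha_X$. Then $C^{\lambda(A)}(F)$ is special. The dimensions of the $C^i(F)$ decrease strictly until they reach $0$.
\item Conversely, let $A$ be any abelian variety, let $0\le k\le\lambda(A)$, and let $d_0>\dots>d_k>d_{k+1}=0$ be integers. There is a special projective manifold $X$ with $\Alb(X)=A$ whose general Albanese fibre satisfies $\dim C^i(F)=d_i$ for $0\le i\le k+1$.
\end{enumerate}
\end{main}

Statement (i) would allow only $k=0$. In Corollary \ref{class} we also determine which orbifolds occur as cores of fibres over a simple abelian variety, and which normal crossing divisors occur as the multiple fibre divisor of $\alpha_X$.

The mechanism behind the counterexamples has been seen before. Orbifold bases do not compose, because a divisor which is exceptional for one fibration need not stay exceptional after composition with another. Campana and Claudon illustrate this for pairs \cite[Ex.~2.8]{CC}. Rousseau and Yamanoi observed that it leaves a gap in the first proof of (ii); see \cite{Ca23}. The closest earlier result is due to OpenAI \cite{O1}, who use it to construct special \emph{open} surfaces with non-special quasi-Albanese fibres, against a claim in an early version of \cite{CDHP}. The projective statement (i) is still quoted there as a theorem. Example \ref{ex1} can be viewed as a compact version of those surfaces, with double fibres in place of the boundary.

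The proof of Theorem \ref{main}(1) keeps the analysis, made in \cite{CC}, of the Iitaka fibration of the relative core. We use Wang's K\"ahler subadditivity theorem \cite{Wa} instead of that of Birkar and Chen \cite{BC}, and we replace the faulty last step by an induction on the torus.

\section{The Albanese fibration}

The following part of \cite[Prop.~5.3]{Ca04}, reproved in \cite{Ca23}, is independent of (i) and (ii).

\begin{thm}[Campana]\label{albfib}
The Albanese map of a special compact K\"ahler manifold is surjective with connected fibres.
\end{thm}

Our main tool consists of two results stated in the introduction of \cite{Wa}. The first is part (II) of the Main Theorem there.

\begin{thm}[Wang]\label{wang}
Let $Y$ be a compact K\"ahler manifold and $D$ an effective $\mathbb Q$-divisor with $(Y,D)$ klt.
\begin{enumerate}[\rm(1)]
\item If $Y\to A$ is a fibration onto a torus, with very general fibre $P$, then $\kappa(Y,D)\ge\kappa(P,D|_P)$.
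\item If $\kappa(Y,D)=0$, then $\alpha_Y$ is surjective with connected fibres.
\end{enumerate}
\end{thm}

By Theorem \ref{albfib}, the first half of Theorem \ref{main} is a case of the next statement.

\begin{thm}\label{bound}
Let $X$ be a special compact K\"ahler manifold, $f:X\to A$ a fibration onto a torus, and $F$ a very general fibre. Then $C^{\lambda(A)}(F)$ is special, and the dimensions of the $C^i(F)$ decrease strictly until they reach $0$. Moreover, $F$ dominates no positive-dimensional manifold of general type.
\end{thm}

We deduce it from a description of the relative core, modelled on \cite[Th.~2.6]{CC}.

\begin{thm}\label{structure}
Let $f:X\to A$ be as in Theorem \ref{bound}, with $\dim A>0$. After a base change by an isogeny onto $A$ and a modification of $X$, there exist a subtorus $T\neq0$ of $A$, a special projective manifold $Z$, a fibration $h:Z\to B:=A/T$, and a fibration
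$$c:X\longrightarrow Z\times_BA$$
over $A$ with the following properties.
\begin{enumerate}[\rm(a)]
\item For very general $a\in A$, with image $b\in B$, the map $X_a\to Z_b$ is the core of $X_a$.
\item No component of $\Delta(c)$ dominates $Z$.
\end{enumerate}
\end{thm}

The second half of Theorem \ref{main} comes from a construction which imposes any prescribed orbifold divisor on the fibres while keeping the total space special. We write $q$ for the irregularity.

\begin{thm}\label{construction}
Let $(Z,\Delta)$ be a smooth projective orbifold with $\Delta=\sum_i(1-\frac1{m_i})D_i\ne0$, where $m_i\ge2$ and the $D_i$ are smooth, possibly disconnected, divisors without common components. Let $T\ne0$ be an abelian variety and $Y=Z\times T$. There are a projective manifold $X$ and a fibration $\pi:X\to Y$, whose general fibre is an abelian variety of dimension $\sum_i(m_i-1)$, such that:
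\begin{enumerate}[\rm(a)]
\item $\Delta(\pi)=\Delta\times T$.
\item If the manifold $Z$ is special, then so is $X$.
\item $q(X\times_YY')=q(Y')$ for every connected finite \'etale cover $Y'\to Y$.
\item Let $Z\to B$ be a fibration with positive-dimensional fibres, where $B$ may be a point. Assume that $K_Z+\Delta$ is big on its general fibre. Then, for general $(b,t)\in B\times T$, the map $\pi^{-1}(Z_b\times\{t\})\to Z_b$ is the core of its source, and its orbifold base is $(Z_b,\Delta|_{Z_b})$.
\end{enumerate}
\end{thm}

\begin{cor}\label{class}
Let $A\neq0$ be an abelian variety.
\begin{enumerate}[\rm(1)]
\item Assume that $A$ is simple, and let $(Z,\Delta)$ be a smooth projective orbifold of general type with $\dim Z>0$. It is the orbifold base of the core of the very general fibre of some special projective manifold fibred over $A$ if and only if the manifold $Z$ is special. If moreover $q(Z)=0$, the fibration can be taken to be the Albanese map.
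\item Let $(A,\Delta)$ be a smooth orbifold. It is the orbifold base of the Albanese map of a special projective manifold if and only if $\Delta$ is not ample.
\end{enumerate}
\end{cor}

The simplest cases of the construction can be checked by hand. The only criterion needed is Lemma \ref{extension}: a fibration with special base, special general fibres and no multiple fibre in codimension one has a special total space.

\begin{ex}[a special threefold with non-special Albanese fibres]\label{ex1}
Let $\Gamma$ be the genus two curve $y^2=x^6-1$, with the involutions
$$\sigma(x,y)=(x,-y),\qquad\iota(x,y)=(-x,y).$$
Then $\Gamma/\sigma=\PP^1$, the quotient $A=\Gamma/\iota$ is an elliptic curve, and $\iota$ has two fixed points. Let $E$ be an elliptic curve and $\tau\in E$ a point of order two. The group $G=(\ZZ/2)^2$ acts on $\Gamma\times\Gamma\times E$ through
$$g_1(u,v,e)=(\sigma u,v,e+\tau),\qquad g_2(u,v,e)=(u,\iota v,-e).$$
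Let $X$ be a projective resolution of the quotient which is an isomorphism over its smooth locus.

\emph{The threefold $X$ is special.} Consider the first projection $X\to\PP^1$. Its general fibre is birational to $(\Gamma\times E)/\langle(\iota,-1)\rangle$. This surface is an elliptic fibration over $A$, with a section given by $\Gamma\times\{0\}$, so it is special. Next choose $v_0$ and $e_0$ with $\iota v_0=v_0$ and $2e_0=\tau$. The curve $\Gamma\times\{v_0\}\times\{e_0\}$ is stable under
$$g_1g_2(u,v,e)=(\sigma u,\iota v,\tau-e),$$
and its general point has trivial stabiliser in $G$. It therefore defines a section of $X\to\PP^1$. So there is no multiple fibre, and Lemma \ref{extension} shows that $X$ is special.

\emph{Its Albanese fibres are not special.} The $G$-invariant holomorphic $1$-forms on $\Gamma\times\Gamma\times E$ are the $\iota$-invariant forms of the second factor, so $q(X)=1$. The second projection $X\to A$ has connected fibres and is thus the Albanese map. Away from the two branch points, its fibre is
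$$F=(\Gamma\times E)/\langle(\sigma,\,e\mapsto e+\tau)\rangle .$$
This involution is free. Hence $F$ has an \'etale double cover which maps onto a curve of genus two, and $F$ is not special.\footnote{The surface $F$ is the one in \cite[Ex.~2.9]{CC}. It is not even weakly special, so using gcd multiplicities instead of infima does not restore (i).}
\end{ex}

Dimension three is the least possible: by Theorem \ref{bound}, one-dimensional Albanese fibres have genus at most one.

\begin{ex}[multiple fibres]\label{ex2}
Replace $\sigma$ by $\iota$ in Example \ref{ex1}. The first projection now maps onto $A$. It has the same general fibre as before and again has a section, so $X$ is special. This time $q(X)=2$, and the Albanese map is the elliptic fibration $X\to A\times A$. For each branch point $z$ of $\Gamma\to A$, it has the double fibre $2\,(E/\tau)$ over the general point of $\{z\}\times A$. This contradicts (ii).
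\end{ex}

\begin{rem}\label{gap}
Let us run the proof of \cite[Th.~2.4]{CC} on Example \ref{ex1}, in the notation used there. The relative core is $c:X\to Y_0=\PP^1\times A$. The Iitaka fibration $g$ of its orbifold base is the projection to $Z=\PP^1$. The divisor $D^0_Z$ is half the sum of the six branch points, so $(Z,D^0_Z)$ is of general type.

The proof then asserts that $(Z,D_Z^0)$ is also the orbifold base of $g\circ c$. This is the false step: $g\circ c$ has a section, so its orbifold base is $(\PP^1,0)$. The reduced components of the six fibres lie over the isolated fixed points of $g_1g_2$. They are mapped to points of $Y_0$, and so they play no part in the computation of $D^0_Z$.
\end{rem}

\begin{rem}\label{nonalg}
For non-algebraic tori we determine the optimal bound only to within one. Let $A^{\rm alg}$ be the largest algebraic quotient of $A$ by a subtorus. The torus $B$ in Theorem \ref{structure} is algebraic, since $Z$ dominates it. Applying Theorem \ref{bound} to $Z\to B$, we see that $\lambda(A)$ can be replaced by $\lambda(A^{\rm alg})+1$. Pulling back the examples of Theorem \ref{main}(2) from $A^{\rm alg}$ gives manifolds which are special by Lemma \ref{extension}. So no bound smaller than $\lambda(A^{\rm alg})$ holds. We do not know which of the two values is optimal.
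\end{rem}

The results above are proved in Section \ref{proofs}. We first give an application.

\section{Universal covers}

Campana and Claudon ask whether specialness depends only on the universal cover \cite[Question 4.1]{CC}. Their Theorem 4.2 is the projective case of the following statement, but its proof uses both (i) and (ii). Theorem \ref{structure} is enough to recover it.

\begin{thm}\label{cover}
Let $X$ and $X'$ be compact K\"ahler manifolds with biholomorphic universal covers. If $X$ is special and $\pi_1(X)$ is virtually abelian, then $X'$ is special.
\end{thm}

According to the preprint \cite{O2}, which we do not use, the hypothesis on $\pi_1(X)$ always holds. This would answer the question completely.

Fix a smooth projective orbifold $(W,\Delta)$ of general type and of dimension $p>0$. Call a meromorphic map $\phi:M\dashrightarrow W$ \emph{adapted} if it has generic rank $p$ and, for all sufficiently divisible $m$, every element of $H^0(W,m(K_W+\Delta))$ pulls back to a holomorphic tensor on $M$. We need the following form of the Kobayashi--Ochiai theorem \cite{KO}, \cite[\S8]{Ca04}. We include the classical argument.

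\begin{lem}\label{schwarz}
There is no adapted map $\Psi:\CC\times\DD^{p-1}\dashrightarrow W$, where $\DD$ is the unit disc.
\end{lem}

\begin{proof}
Write $m(K_W+\Delta)\sim H+N$ with $H$ very ample and $N$ effective. Multiplying a basis of $H^0(W,H)$ by the equation of $N$ gives forms $s_j$. Off $N+\Delta$, the volume form $\nu_0=(\sum|s_j|^2)^{1/m}$ satisfies $\ddb\log\nu_0=\omega$, where $\omega$ is a K\"ahler form on $W$.

Write $\Delta=\sum(1-\beta_k)D_k$ with $0<\beta_k<1$. Let $\sigma_k$ be the equation of $D_k$, measured in a smooth metric with Chern connection $\nabla$. Put $\nu=\nu_0\exp(\varepsilon\sum|\sigma_k|^{2\beta_k})$. For small $\varepsilon>0$,
$$\ddb\log\nu\ \ge\ \tfrac12\omega+\varepsilon\sum\beta_k^2|\sigma_k|^{2\beta_k-2}\,i\nabla\sigma_k\wedge\overline{\nabla\sigma_k}.$$
As $\Delta$ has normal crossings, the $p$-th power of the right side is at least a positive constant times $\omega^p\prod|\sigma_k|^{2\beta_k-2}$. This in turn is at least a positive constant times $\nu$.

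Suppose that $\Psi$ is adapted, and let $e^v$ be the density of $\Psi^*\nu$. Then $v$ is locally bounded above. Outside the zero set of some holomorphic function $\xi\not\equiv0$, it is smooth and strictly plurisubharmonic, with $\det(v_{j\bar k})\ge c\,e^v$ for a constant $c>0$.

On the polydisc of radii $(r_j)=(R,\frac12,\dots,\frac12)$, put $e^w=\prod r_j^2(r_j^2-|z_j|^2)^{-2}$, so that $\det(w_{j\bar k})=2^pe^w$. For $\delta>0$, the function $v-w+\delta\log|\xi|^2$ has an interior maximum at a point where $\xi\ne0$. At that point $(v_{j\bar k})\le(w_{j\bar k})$, hence $e^{v-w}\le2^p/c$. Letting $\delta\to0$ gives $e^v\le2^pe^w/c$ wherever $\xi\ne0$ on the polydisc. Letting $R\to\infty$ gives $e^v=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Write $\tilde A$ for the universal cover of a torus $A$. After a finite \'etale cover, $\pi_1(X)$ is free abelian. The universal cover of $X$ is then $X\times_A\tilde A$ with $A=\Alb(X)$. If $X'$ is not special, a neat model of a fibration of general type on $X'$ gives an adapted map from this cover to some $(W,\Delta)$. By Theorem \ref{albfib}, it suffices to prove:
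\begin{quote}
\emph{if $X$ is special and $X\to A$ is a fibration onto a torus, then $\hat X=X\times_A\tilde A$ has no adapted map $\phi$.}
\end{quote}

We use induction on $\dim A$. For $A=0$ this holds because $X$ is special. Otherwise apply Theorem \ref{structure}. The isogeny does not change $\hat X$, and $\phi$ stays adapted after the modification. Put $\hat Z=Z\times_B\tilde B$. A linear splitting $\tilde A=\tilde B\oplus\tilde T$ identifies $Z\times_B\tilde A$ with $\hat Z\times\tilde T$. The fibration $\hat X\to\hat Z\times\tilde T$ induced by $c$ has special fibres over a dense set. By Lemma \ref{factor}, $\phi$ descends to
$$\psi:\hat Z\times\tilde T\dashrightarrow W.$$
By Theorem \ref{structure}(b) and \eqref{descent}, $\psi$ is adapted on $U\times\tilde T$ for a dense open set $U\subset\hat Z$.

Suppose that $\psi$ is not constant along $\tilde T$. Choose $x\in U\times\tilde T$ at which $\psi$ is a submersion, and $v\in\tilde T$ with $d\psi_x(v)\ne0$. Then choose $j:\DD^{p-1}\to U\times\tilde T$, with $j(0)=x$, such that $(w,y)\mapsto\psi(j(y)+wv)$ has rank $p$ at the origin. This map is adapted on $\CC\times\DD^{p-1}$, contradicting Lemma \ref{schwarz}.

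So $\psi$ factors through $\hat Z$. Consequently $\phi$ descends along the \'etale covering $\hat X\to X\times_B\tilde B$, and the descended map is adapted. Since $\dim B<\dim A$, this contradicts the induction hypothesis.
\end{proof}

\section{Proofs}\label{proofs}

\begin{proof}[Proof of Theorem \ref{structure}]\leavevmode

\noindent\textbf{First step: the relative core.}
Let $c_1:X\to Y$ be a neat model of the relative core of $f$, with $X$ and $Y$ K\"ahler. Put $D=\Delta(c_1)$, and let $u:Y\to A$ be the induced fibration. The orbifold $(Y,D)$ is smooth, hence klt.

For general $a$, the orbifold divisor of $X_a\to Y_a$ is at most $D|_{Y_a}$. Indeed, each of its components lies in $Q\cap Y_a$ for one of the finitely many prime divisors $Q$ in the discriminant of $c_1$. A component of $c_1^*Q$ which computes $m_{c_1}(Q)$ cuts out on $X_a$ a divisor mapping onto $Q\cap Y_a$, and its multiplicity is unchanged by generic smoothness.

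By Theorem \ref{campana}(1), $K_Y+D$ is therefore big on the very general fibre of $u$. Theorem \ref{wang}(1) and the specialness of $X$ give
$$0\le\kappa(Y,D)<\dim Y.$$
For divisible $m$, the spaces $H^0(Y,m(K_Y+D))$ do not depend on the neat model. Passing to a higher one, we may assume that the Iitaka fibration $g:Y\to Z$ of $K_Y+D$ is holomorphic, with $Z$ smooth and projective. Its very general fibre $(Y_z,D_z)$ is a smooth orbifold of positive dimension with $\kappa(Y_z,D_z)=0$.

\medskip\noindent\textbf{Second step: the fibres of $g$.}
By Theorem \ref{wang}(2), $Y_z\to\Alb(Y_z)$ is a fibration. Dividing $\Alb(Y_z)$ by the identity component of the kernel of $\Alb(Y_z)\to A$, we factor $u|_{Y_z}$ as
$$Y_z\xrightarrow{\ \mu_z\ }T_z\longrightarrow A.$$
Here $\mu_z$ is a fibration onto a torus, and the second map is finite \'etale onto a translate of a subtorus.

By generic base change, for a suitable $m$ the sheaf $u_*\mathcal O_Y(m(K_Y+D))$ defines a meromorphic map over $A$ which is an immersion on a dense Zariski open set $Y^*\subset Y$. Thus $K_Y+D$ is big on every subvariety of a fibre of $u$ that meets $Y^*$. This applies to the general fibre $P$ of $\mu_z$, on which $K_Y+D$ restricts to $K_P+D|_P$. Theorem \ref{wang}(1) gives
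$$0=\kappa(Y_z,D_z)\ge\dim P.$$
Hence $\mu_z$ is bimeromorphic.

Moreover $D_z$ is $\mu_z$-exceptional. To see this, note that $K_{Y_z}$ is represented by an effective divisor containing every $\mu_z$-exceptional divisor. So $K_{Y_z}+D_z\ge\varepsilon\mu_z^*(\mu_{z*}D_z)$ for small $\varepsilon>0$. A nonzero effective divisor on a torus has positive Iitaka dimension, and therefore $\mu_{z*}D_z=0$.

\medskip\noindent\textbf{Third step: the isogeny.}
Write $A=\tilde A/\Lambda$. The image $\Lambda_0$ of $\pi_1(Y_z)$ in $\Lambda$ is the same for all smooth fibres of $g$. Choose a complement $\Lambda_1$ of $\Lambda\cap\RR\Lambda_0$ in $\Lambda$, and put
$$A'=\tilde A/(\Lambda_0\oplus\Lambda_1),\qquad T=\RR\Lambda_0/\Lambda_0\subset A',\qquad B=A'/T.$$
By the second step, $T$ is a complex subtorus of dimension $\dim Y_z>0$.

Let $X'$ and $Y'$ be the pull-backs of $X$ and $Y$ to $A'$. They are connected, and $X'$ is special. The cover $Y'\to Y$ is trivial over $Y_z$, and each copy of $Y_z$ maps bimeromorphically onto a translate of $T$.

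Let $Z'$ be a projective resolution of the Stein factorisation of $Y'\to Z$. It is special, since $X'$ dominates it. The fibration $Y'\to B$ factors through a meromorphic map $h:Z'\dashrightarrow B$. This map is holomorphic because $B$ is a torus, and it is a fibration. The resulting map
$$\eta:Y'\dashrightarrow Z'\times_BA'$$
is bimeromorphic on the very general fibre over $Z'$, so it is bimeromorphic. Let $c$ be the composite of $X'\to Y'$ with $\eta$, made holomorphic by modifying $X'$. Then (a) holds.

Over a dense Zariski open subset of $Z'$, the map $\eta$ is a proper modification. By the second step it contracts the pull-back of $D$ there. So a prime divisor of $Z'\times_BA'$ which dominates $Z'$ has a strict transform on $Y'$, and this is not a component of the pull-back of $D$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
We use induction on $\lambda(A)$. If $A=0$, then $F=X$ is special. Otherwise, Theorem \ref{structure} shows that $C(F)$ is birational to a very general fibre of $Z\to B$. Here $Z$ is special and $\lambda(B)\le\lambda(A)-1$. By induction $C^{\lambda(B)+1}(F)$ is special. The later terms of the sequence are points, so $C^{\lambda(A)}(F)$ is special.

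If two consecutive terms had the same positive dimension, they would be bimeromorphic. The sequence would then be stationary and would never reach a point.

Finally, by Lemma \ref{factor}, a dominant map from $F$ to a positive-dimensional manifold of general type would factor successively through every $C^i(F)$. It would thus be constant, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{construction}]\leavevmode

\noindent\textbf{First step: the construction.}
We begin by adding auxiliary divisors, as in Kawamata's covering trick \cite{Ka}. Choose general very ample divisors $H_i,H'_i$ on $Z$ such that $D_i+H_i$ and $H_i+H_i'$ are divisible by $m_i$ in $\operatorname{Pic}(Z)$. Choose general very ample divisors $\Theta_i$ on $T$, divisible by $m_i$ in $\operatorname{Pic}(T)$. We use the same letters for their pull-backs to $Y$. Then
$$\Sigma=\sum_i(D_i+H_i+H_i'+\Theta_i)$$
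is reduced with simple normal crossings. There are rational functions $u_i,v_i$ on $Y$ with
$$\operatorname{div}u_i\equiv D_i+H_i,\qquad\operatorname{div}v_i\equiv H_i+H'_i+\Theta_i\pmod{m_i}.$$

Let $V$ be the normalisation of $Y$ in the field generated by all the $u_i^{1/m_i}$ and $v_i^{1/m_i}$. The cover $V\to Y$ is \'etale off $\Sigma$, and its Galois group is a subgroup of $G=\prod_i(\ZZ/m_i)^2$. An arc $\gamma$ in $Y$, not contained in $\Sigma$, has monodromy $\theta(\gamma)\in G$ with components
\begin{equation}\label{monodromy}
\theta_i(\gamma)=\bigl(\gamma\cdot(D_i+H_i),\ \gamma\cdot(H_i+H_i'+\Theta_i)\bigr).
\end{equation}
Arcs transverse to $D_i$ and to $\Theta_i$ at general points give the standard generators of $G$. So the Galois group is all of $G$. For the same reason, $V\times_YY'$ is irreducible for every connected finite \'etale cover $Y'\to Y$.

Next fix an elliptic curve $E_0$, and put
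$$E_i=\Bigl\{x\in E_0^{m_i}:\ \sum_jx_j=0\Bigr\}\simeq E_0^{m_i-1}.$$
Let $\rho_i$ be the cyclic shift of the coordinates. Let $\tau_i=(e_i,\dots,e_i)$, where $e_i\in E_0$ has order exactly $m_i$. Since $\rho_i\tau_i=\tau_i$, the formula
$$(j,k)\cdot x=\rho_i^kx+j\tau_i$$
defines an action of $(\ZZ/m_i)^2$ on $E_i$. The endomorphism $1-\rho_i$ has finite kernel, so it is surjective. It follows that
\begin{equation}\label{fixed}
\begin{gathered}
\text{the elements $(j,1)$ and $(0,k)$ have fixed points on $E_i$,}\\
\text{the element $(j,0)$ has none unless $j=0$ in $\ZZ/m_i$.}
\end{gathered}
\end{equation}

Put $E=\prod E_i$. The quotient $(V\times E)/G$ is a smooth $E$-bundle over $Y\setminus\Sigma$. Let $X$ be a projective resolution which leaves this part unchanged, and let $\pi:X\to Y$ be the projection.

\begin{claim}
An arc $\gamma$ in $Y$, not contained in $\Sigma$, lifts to $X$ if and only if $\theta=\theta(\gamma)$ has a fixed point on $E$.
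\end{claim}

Let $n=|G|$ and $\zeta=e^{2\pi i/n}$. The arc $w\mapsto\gamma(w^n)$ lifts to an arc $\tilde\gamma$ in $V$ with $\tilde\gamma(\zeta w)=\theta\tilde\gamma(w)$. A lift of $\gamma$ to $X$ determines, for $w\neq0$, a holomorphic map $(\tilde\gamma,x)$ to $V\times E$ with $x(\zeta w)=\theta x(w)$. This map extends over $0$, because $V\times E$ is finite over its quotient. Then $x(0)$ is fixed by $\theta$.

Conversely, if $\theta$ fixes $x_0$, then $(\tilde\gamma,x_0)$ descends to a lift of $\gamma$ to $(V\times E)/G$. This lifts to $X$ by properness. The claim is proved.

\medskip\noindent\textbf{Second step: multiplicities and specialness.}
We compute multiplicities by means of \eqref{arcs} and the claim. An arc transverse to $H_i$, $H'_i$ or $\Theta_i$ at a general point has $\theta_i=(1,1)$, $(0,1)$ or $(0,1)$ respectively, and its other components vanish. By \eqref{fixed} it lifts. An arc $\gamma$ through a general point of $D_i$ has $\theta_i=(\gamma\cdot D_i,0)$, so it lifts exactly when $m_i$ divides $\gamma\cdot D_i$. This proves (a).

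For general $z\in Z$, the monodromy of any arc in $\{z\}\times T$ has components of the form $(0,k)$. So $X_z\to T$ has no multiple fibre in codimension one. Its general fibre is $E$, and $X_z$ is special by Lemma \ref{extension}.

We now show that $X\to Z$ has no multiple fibre in codimension one either. Let $\gamma_1$ be an arc transverse to a prime divisor $Q\subset Z$ at a general point. If $Q\subset D_i$, let $\gamma_2$ be an arc in $T$ transverse to $\Theta_i$ at a general point. Otherwise let $\gamma_2$ be a general constant arc. Every component of the monodromy of $(\gamma_1,\gamma_2)$ is then $(0,0)$, $(0,1)$ or $(1,1)$. Hence $\gamma_1$ lifts to $X$. A second application of Lemma \ref{extension} gives (b).

\medskip\noindent\textbf{Third step: the irregularity.}
Let $V'$ be an equivariant resolution of $V\times_YY'$. A holomorphic $1$-form on $X\times_YY'$ pulls back to a sum $\omega_1+\omega_2$ of $G$-invariant holomorphic forms on $V'$ and on $E$. We have $\omega_2=0$, since each $1-\rho_i$ is an isogeny. The form $\omega_1$ descends to a holomorphic form on the manifold $Y'$. This proves (c).

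\medskip\noindent\textbf{Fourth step: the core of a fibre.}
Take $(b,t)$ general. Then $F=\pi^{-1}(Z_b\times\{t\})$ is smooth and connected, $t$ lies on no $\Theta_i$, and $\Sigma$ cuts out a reduced simple normal crossing divisor on $Z_b\times\{t\}$. Let $g:F\to Z_b$ be the projection and $\Delta_b=\Delta|_{Z_b}$. The argument for (a) gives $\Delta(g)=\Delta_b$.

The map $g$ need not be neat. So we check directly that sections of $m(K_{Z_b}+\Delta_b)$ pull back to holomorphic tensors on $F$ when all the $m_i$ divide $m$. It suffices to work at a general point $x$ of a prime divisor $P\subset F$.

Number the $D_i$ through $g(x)$ as $D_1,\dots,D_l$; we may assume $l\ge1$. Take coordinates $z_1,\dots,z_p$ on $Z_b$ at $g(x)$, with $D_i=\{z_i=0\}$ for $i\le l$. A local generator of $\mathcal O(m(K_{Z_b}+\Delta_b))$ is
$$s=\prod_{i\le l}z_i^{m/m_i}\cdot\omega^{\otimes m},\qquad\omega=\frac{dz_1\wedge\dots\wedge dz_p}{z_1\cdots z_l}.$$
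The pull-back of a logarithmic form has at most a simple pole along $P$. Since $x$ is general, every component of $\Sigma$ through $g(x)$ contains $g(P)$. There are two cases.
\begin{itemize}
\item Suppose that some $H_j$ or $H'_j$ passes through $g(x)$. Then $l<p$, and we may take its equation to be $z_p$. The form $\omega/z_p$ is still logarithmic, and $g^*z_p$ vanishes on $P$. So $g^*\omega$ is holomorphic at $x$, and so is $g^*s$.
\item Otherwise, let $n_i>0$ be the order of $g^*z_i$ along $P$, for $i\le l$. An arc transverse to $P$ at $x$ projects to an arc with $\theta_i=(n_i,0)$. That arc lifts, so $m_i$ divides $n_i$ by \eqref{fixed}. The first factor of $g^*s$ thus vanishes to order at least $m$ along $P$, and $g^*s$ is holomorphic at $x$.
\end{itemize}
As $K_{Z_b}+\Delta_b$ is big, $g$ is of general type. Its general fibre $E$ is special, so $g$ is the core of $F$. This proves (d).
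\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
We use the fact that a fibration $X\to A$ onto an abelian variety with $q(X)=\dim A$ is the Albanese map. If $k=0$, take $X=\PP^{d_0}\times A$. Otherwise choose an isogeny $A\to T_1\times\dots\times T_k$ with all $T_i\ne0$, and put $B_i=T_{i+1}\times\dots\times T_k$.

By descending induction on $i$, we construct special projective manifolds $Z^{(i)}$, fibred over $B_i$, such that:
\begin{itemize}
\item the general fibre and its successive cores have dimensions $d_i,\dots,d_k,0$;
\item $q(Z^{(i)}\times_{B_i}B')=\dim B_i$ for every isogeny $B'\to B_i$.
\end{itemize}
Start with $Z^{(k)}=\PP^{d_k}$ over the point $B_k$. Given $Z=Z^{(i)}$ with $i\ge1$, choose a smooth divisor $D\ne0$ with $K_Z+\frac12D$ ample. Theorem \ref{construction}, applied to $(Z,\frac12D)$ and $T_i$, gives an elliptic fibration $X\to Z\times T_i$ with $X$ special. Put
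$$Z^{(i-1)}=X\times\PP^{d_{i-1}-d_i-1}.$$
This manifold is special by Lemma \ref{extension}. Its general fibre over $B_{i-1}$ has dimension $d_{i-1}$. By (d), the base of the core of that fibre is the general fibre of $Z\to B_i$, since a factor $\PP^r$ does not change the core. This gives the first property.

By (c), it suffices to check the second property for $Z\times T_i$. It holds there by induction, because every isogeny onto $B_i\times T_i$ is dominated by a product of isogenies.

Finally, the \'etale cover $Z^{(0)}\times_{B_0}A$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{class}]
(1) Necessity is Theorem \ref{bound} with $\lambda(A)=1$. If $Z$ is special, then $\Delta\ne0$, and we apply Theorem \ref{construction} with $T=A$ and $B$ a point. The last assertion follows from (c).

(2) Necessity is the first step of the argument of \cite{Ca23}, which does not use (i). Suppose that $\Delta=\Delta(\alpha_X)$ is ample. Let $(Y,D)$ be the orbifold base of a neat model of $\alpha_X$, with $\mu:Y\to A$ birational. As in the second step of the proof of Theorem \ref{structure}, $K_Y+D\ge\varepsilon\mu^*\Delta$. So $K_Y+D$ is big, and $X$ is not special.

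Conversely, suppose that $\Delta$ is not ample. If $\Delta=0$, take $X=A$. Otherwise the support of $\Delta$ is stable under a nonzero abelian subvariety. So $\Delta$ is the pull-back of a smooth orbifold divisor $\Delta_B$ on the quotient $B$ of $A$ by this subvariety. By Poincar\'e reducibility, $A\to B$ is the first component of an isogeny $A\to B\times T$ with $T\ne0$. Apply Theorem \ref{construction} to $(B,\Delta_B)$ and $T$, and pull back to $A$. Properties (a), (b) and (c) give the result.
\end{proof}

\section{The Kobayashi pseudo-distance}

Specialness is conjecturally equivalent to the vanishing of the Kobayashi pseudo-distance $d_X$. The analogues of (i) and (ii) for manifolds with $d_X\equiv0$ are left open in \cite[\S6]{CC}. They fail as well.

\begin{prop}
The threefolds of Examples \ref{ex1} and \ref{ex2} satisfy $d_X\equiv0$. The general Albanese fibre $F$ of the first satisfies $d_F\not\equiv0$.
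\end{prop}

\begin{proof}
A general fibre $S$ of the first projection is an elliptic surface with a section over an elliptic curve. So $d_S$ vanishes on a dense set, and then everywhere by continuity. All these surfaces meet the section of the first projection, which is a rational or elliptic curve. Continuity now gives $d_X\equiv0$.

The pseudo-distance in $F$ between the images of $(u,e)$ and $(u',e')$ is the minimum of $d_\Gamma(u,u')$ and $d_\Gamma(u,\sigma u')$. It is positive unless $u'\in\{u,\sigma u\}$.
\end{proof}

\appendix
\section{Orbifold background}

\subsection{Orbifold bases}
Manifolds are connected. A \emph{fibration} is a proper surjective holomorphic map with connected fibres. A meromorphic fibration is a map which becomes a fibration after modifications. \emph{General} means outside a proper analytic subset. \emph{Very general} means outside a countable union of such subsets.

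A \emph{smooth orbifold} $(Y,\Delta)$ is a manifold with a divisor $\Delta=\sum(1-\frac1{m_i})D_i$ of simple normal crossing support, where the $m_i$ are positive integers. We write $\kappa(Y,\Delta)$ for the Iitaka dimension of $K_Y+\Delta$. The orbifold is of general type if $K_Y+\Delta$ is big.

Let $g:X\to Y$ be a fibration of manifolds and $Q\subset Y$ a prime divisor. Let $m_g(Q)$ be the least multiplicity in $g^*Q$ of a component which maps onto $Q$. The \emph{orbifold base} of $g$ is $(Y,\Delta(g))$, where
$$\Delta(g)=\sum_Q\Bigl(1-\frac1{m_g(Q)}\Bigr)Q.$$
We say that $g$ has no multiple fibre in codimension one if $\Delta(g)=0$.

An \emph{arc} is a holomorphic germ $\gamma:(\CC,0)\to Y$, and $\gamma\cdot Q$ is its intersection number with $Q$ at $0$. For a general point $y\in Q$,
\begin{equation}\label{arcs}
m_g(Q)=\min\{\gamma\cdot Q:\ \gamma(0)=y,\ \gamma\text{ lifts to }X\}.
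\end{equation}
Indeed, only components of $g^*Q$ which map onto $Q$ meet the fibre over $y$, and an arc transverse to one of least multiplicity attains the minimum. In particular, modifying $X$ does not change $\Delta(g)$.

If $m_g(Q)=1$, then $g$ has a local section near $y$. By Hartogs' theorem, for any meromorphic covariant tensor $s$ on $Y$,
\begin{equation}\label{descent}
\text{if $\Delta(g)=0$ and $g^*s$ is holomorphic, then $s$ is holomorphic.}
\end{equation}

\subsection{Special manifolds and the core}

\begin{defi}
Let $\phi:M\dashrightarrow W$ be a meromorphic map of generic rank $p$ from a manifold to a compact manifold of dimension $p>0$. Let $R_m(\phi)$ be the space of meromorphic $m$-canonical forms on $W$ which pull back to holomorphic sections of $(\Omega_M^p)^{\otimes m}$. The map $\phi$ is \emph{of general type} if some $R_m(\phi)$ contains forms $s_0,\dots,s_p$ with $s_1/s_0,\dots,s_p/s_0$ algebraically independent.

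A compact K\"ahler manifold $X$ is \emph{special} if $\kappa(X,L)<p$ for every $p>0$ and every rank one subsheaf $L\subset\Omega^p_X$.
\end{defi}

A special manifold has no map of general type, as one sees by saturating $\phi^*K_W$ in $\Omega^p_X$. We use the following foundational results of \cite{Ca04}.

\begin{thm}[Campana]\label{campana}
Let $X$ be a compact K\"ahler manifold.
\begin{enumerate}[\rm(1)]
\item For a fibration $g:X\to Y$ onto a manifold and $m$ sufficiently divisible,
$$R_m(g)\subset H^0(Y,m(K_Y+\Delta(g))).$$
Equality holds if $g$ is \emph{neat}. This means that its orbifold base is smooth and that some bimeromorphic morphism from $X$ to a manifold contracts all the $g$-exceptional divisors. Every meromorphic fibration has neat models above any given model.
\item $X$ is special if and only if it has no meromorphic fibration of general type.
\item Tori and projective spaces are special. Specialness is preserved by bimeromorphic maps, dominant meromorphic images and finite \'etale covers.
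\item Up to bimeromorphic equivalence, $X$ has a unique meromorphic fibration which has special very general fibres and is constant or of general type. This is its \emph{core}. Every fibration $X\to A$ factors through a meromorphic fibration, its \emph{relative core}, which induces the core on the very general fibre.
\end{enumerate}
\end{thm}

\subsection{Fibrations with special fibres}
For compact $M$, the next lemma is Campana's factorisation theorem \cite{Ca04}. We give a proof, since we also need it for non-compact $M$.

\begin{lem}\label{factor}
Let $h:M\to N$ be a fibration of manifolds whose fibres over a dense subset of $N$ are special compact K\"ahler manifolds. Every map $\phi:M\dashrightarrow W$ of general type factors meromorphically through $h$.
\end{lem}

\begin{proof}
Take $s_0,\dots,s_p\in R_m(\phi)$ as in the definition. Let $r$ be the generic rank of $\phi$ along the fibres of $h$, and suppose that $r>0$. By density, we can choose a regular value $n$ with special fibre $S=h^{-1}(n)$, and a point $x\in S$, such that:
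\begin{itemize}
\item $\phi$ is a submersion at $x$, and $\phi|_S$ has rank $r$ at $x$;
\item at $\phi(x)$, the form $s_0$ is regular and nonzero, and the $s_i/s_0$ are local coordinates.
\end{itemize}

Filter $\Omega^p_M|_S$ by the number of factors coming from $T_n^*N$. Near $x$, the line $\phi^*K_W$ lies in the step of index $p-r$. It has nonzero image in the graded piece $\bigwedge^{p-r}T_n^*N\otimes\Omega^r_S$. This image lies in $\bigwedge^{p-r}T_n^*N\otimes L$, where $L\subset\Omega_S^r$ is the saturated rank one subsheaf generated by the pull-backs of $r$-forms on $W$.

Project the tensors $\phi^*s_i|_S$ to the $m$-th tensor power of this graded piece, and contract with a general linear form on $\bigwedge^{p-r}T_n^*N$. We obtain sections $s'_i\in H^0(S,L^{\otimes m})$ with $s'_0\ne0$ and $s'_i/s'_0=\phi^*(s_i/s_0)|_S$. They define a map of rank $r$. So $\kappa(S,L)\ge r$, contradicting the specialness of $S$.

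Hence $\phi$ is constant on the general fibre of $h$. Since $h$ is proper, the image in $N\times W$ of the graph of $\phi$ is analytic. It is the graph of the required map.
\end{proof}

\begin{lem}\label{extension}
Let $h:X\to N$ be a fibration of compact K\"ahler manifolds with $\Delta(h)=0$. If $N$ and the very general fibre of $h$ are special, then $X$ is special.
\end{lem}

\begin{proof}
Otherwise $X$ has a map $\phi$ of general type. By Lemma \ref{factor}, $\phi=\psi\circ h$. By \eqref{descent}, $R_m(\psi)=R_m(\phi)$ for all $m$. So $\psi$ is of general type, contradicting the specialness of $N$.
\end{proof}

\end{document}
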